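\documentclass[11pt,a4paper,reqno]{amsproc}

\usepackage{amsfonts,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\I{\mathrm{i}}
\def\D{{\mathbb D}}
\def\C{{\mathbb C}}
\def\scal#1#2{\langle #1, #2\rangle}

\title[The planar bubble in a uniform stream]
{The planar bubble in a uniform stream}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine all two-dimensional bubbles with surface tension which are
steady in a uniform potential flow and whose pressure is not below the
ambient one. No symmetry, convexity or smallness is assumed. There is at most
one bubble for each value of the pressure, and the bubbles form a single arc
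which starts at the circle, passes through McLeod's explicit solution, and
ends when the two stagnation points meet. The same result describes the
equilibria of a planar conducting drop in a uniform electric field. As an
application, the convex bubbles are identified as the only extremals of a
sharp inequality between perimeter, area and added mass.
\end{abstract}

\maketitle

\section{Introduction}

A Jordan domain $\Omega\subset\C$ with boundary of class $C^2$ will be called
a \textit{bubble} with parameter $\gamma\in\mathbb R$ if there is a function
$\psi\in C^1(\C\setminus\Omega)$, harmonic outside $\overline\Omega$, such
that $\nabla\psi\to(0,1)$ at infinity and
\begin{equation}\label{bubble}
\psi=0,\qquad \kappa=|\nabla\psi|^2-\gamma\qquad\text{on }\partial\Omega .
\end{equation}
Here $\kappa$ is the curvature, counted positive for a disk. In physical terms,
$\psi$ is the stream function of an ideal fluid of density $\varrho$ flowing
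with speed $U$ past a gas bubble with surface tension $\sigma$, and
(\ref{bubble}) combines the laws of Bernoulli and Young--Laplace. The unit of
length is $2\sigma/\varrho U^2$, and
\begin{equation*}
\gamma=1-\frac{p_b-p_\infty}{\frac12\varrho U^2},
\end{equation*}
where $p_b$ is the pressure in the bubble and $p_\infty$ the ambient pressure.
Thus $\gamma\le1$ means that $p_b\ge p_\infty$. If $\psi$ is read as an
electrostatic potential, (\ref{bubble}) becomes the equilibrium condition for a
conducting drop in a uniform field \cite{Garabedian}, \cite{KSV}, \cite{HW}.

In 1955 E.~B.~McLeod \cite{McLeod} found an explicit solution for $\gamma=0$.
Its exterior is the image of the unit disk under
\begin{equation}\label{mcleod}
z=\frac13\Bigl(\frac1w-\frac23\,w-\frac1{27}\,w^3\Bigr).
\end{equation}
P.~R.~Garabedian \cite{Garabedian} later studied the electrostatic problem by
variational methods. The global picture comes from the computations of
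J.-M.~Vanden-Broeck and J.~B.~Keller \cite{VBK} and of P.~N.~Shankar
\cite{Shankar}. These show a family of symmetric shapes which are almost
circular for large negative $\gamma$, acquire two dimples when $\gamma$ becomes
positive, and pinch off at $\gamma\approx0.4537$. The singularities of the
corresponding conformal maps were described by S.~Tanveer \cite{Tanveer}; see
also \cite{Crowdy}.

The computations leave open whether the whole family really exists, and whether
there are other bubbles, possibly without symmetry and far from the known ones.
Uniqueness cannot be taken for granted in such problems. If the uniform stream
is replaced by a pure circulation there are infinitely many branches of
solutions \cite{WC}, and the sharp initial range of Weber numbers in which only
the circle occurs was found only recently, by L.~Niebel \cite{Niebel}. For
bubbles in a straining flow \cite{KTC}, and for nearly spherical bubbles in
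space \cite{MNS}, local existence and uniqueness theorems are available. We
know of no global classification for (\ref{bubble}).

In this paper we give one for all $\gamma\le 1$. The main result
(Theorem~\ref{th:main}) is that there is a number $\gamma_*\in(0,1)$ such that,
up to translation,
\begin{equation*}
\text{the number of bubbles with parameter $\gamma$ is }
\begin{cases}
1 & \text{if } \gamma<\gamma_*,\\
0 & \text{if } \gamma_*\le\gamma\le1 .
\end{cases}
\end{equation*}
Each of these bubbles has an analytic boundary and two axes of symmetry, and as
$\gamma\to\gamma_*$ its two stagnation points come into contact. The bubbles
are produced by an explicit convergent iteration. The classification includes
all convex bubbles, since convexity forces $\gamma\le0$. The range $\gamma>1$
is not settled here. In a bubble of that kind the fluid along the boundary would
have to move, on average, against the stream (Section~\ref{sec:low}).

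The unknown we work with is the square root $s$ of the derivative of the
exterior conformal map. The use of this square root, together with Cauchy's
inequality for the coefficients of a product, goes back to T.~Carleman
\cite{Carleman}, and Niebel \cite{Niebel} applied it to the problem with
circulation. Two further observations lead to uniqueness. First, the
Fourier coefficients of the unit normal are explicit in terms of the conformal
map. Since the normal has modulus one and the area is positive, this bounds the
perimeter and the size of any bubble with $0<\gamma\le1$. Secondly, the bounds
are strong enough to make every bubble a strict minimizer of an energy, in a
class which contains all other bubbles with the same $\gamma$.

In Section~\ref{sec:conf} we turn (\ref{bubble}) into equations for the Taylor
coefficients of $s$. Uniqueness is proved in Section~\ref{sec:uniq}. In
Section~\ref{sec:fam} we construct the family and complete the classification,
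and Section~\ref{sec:iso} contains the isoperimetric inequality.

\section{The equation in conformal coordinates}\label{sec:conf}

\subsection{Preliminary remarks}
Let $\Omega$ be a bubble. We orient $\partial\Omega$ counterclockwise and regard
the outer unit normal $n$ as a complex number, so that $dn=\kappa\,dz$. The
complex velocity $W'=\psi_y+\I\psi_x$ is holomorphic outside
$\overline\Omega$, and $W'dz$ is real along $\partial\Omega$. Hence
$|W'|^2dz=\overline{W'^2dz}$ there, and the second condition in (\ref{bubble})
reads
\begin{equation}\label{force}
dn=\overline{W'^2\,dz}-\gamma\,dz .
\end{equation}
This is the differentiated form of the droplet equation in \cite{KSV}. If
$W'=1+c/z+\dots$ at infinity, then integration of (\ref{force}) over
$\partial\Omega$ gives $c=0$. So there is no circulation, and
$\psi=\im z+O(1)$.

For a function $h$ on the unit circle we denote by $h_k$ the Fourier coefficient
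of $w^k$, and we put $\scal{g}{h}=\sum g_k\bar h_k$ and $\|h\|^2=\scal hh$.

\subsection{The square root of the derivative}
Let $\mathcal S$ be the class of functions
\begin{equation*}
s(w)=1+s_2w^2+s_3w^3+\dots
\end{equation*}
which are holomorphic in the unit disk $\D$ and continuous in $\overline\D$.
With $s\in\mathcal S$ we associate
\begin{equation*}
m(w)=\sum_{k\ge2}\frac{(s^2)_k}{k-1}\,w^k,\qquad
f(w)=\frac{1-m(w)}{w},\qquad
D(s)=\sum_{k\ge2}(k-1)|m_k|^2 .
\end{equation*}
Note that $f'=-s^2/w^2$ and $m_2=2s_2$.

Let $\Omega$ be any Jordan domain with $C^2$ boundary. After a translation, its
exterior is the conformal image of $\D$ under $z=Rf(w)$ for a unique $R>0$ and
a unique $s\in\mathcal S$, and $s$ has no zeros in $\overline\D$. The boundary
behaviour used here is Kellogg's theorem \cite[Theorem~3.5]{Pommerenke}. The
perimeter and the area are
\begin{equation}\label{LA}
L=2\pi R\,\|s\|^2,\qquad A=\pi R^2\,(1-D(s)).
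\end{equation}
In particular,
\begin{equation}\label{areath}
4|s_2|^2\le D(s)<1 .
\end{equation}
The complex potential of the uniform flow without circulation is $W=R(w+1/w)$.
Therefore
\begin{equation}\label{Wprime}
W'=\frac{dW}{dz}=\frac{1-w^2}{s^2}=1-\frac{R^2(1+2s_2)}{z^2}+\dots ,
\end{equation}
and the stagnation points correspond to $w=\pm1$.

\subsection{Equations for the coefficients}
Set
\begin{equation*}
\beta=\gamma R,\qquad \nu=\frac{s}{\bar s},\qquad g=\frac{(1-w^2)^2}{s^2}.
\end{equation*}
The boundary is traced counterclockwise when $w=e^{-\I\theta}$ and $\theta$
increases, and then
\begin{equation*}
dz=\I R\,\frac{s^2}{w}\,d\theta,\qquad n=\frac{\nu}{w},\qquad
W'^2dz=\I R\,\frac gw\,d\theta .
\end{equation*}
Thus (\ref{force}) is equivalent to the identity
\begin{equation}\label{master}
\sum_{k\in\mathbb Z}(k-1)\nu_kw^k=Rw^2\bar g+\beta s^2
\end{equation}
on the unit circle. Since $g=1-2(1+s_2)w^2+\dots$, comparison of coefficients
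gives
\begin{equation}\label{nu}
\nu_0=2R(1+\bar s_2)-\beta,\qquad \nu_2=R+2\beta s_2,\qquad
\nu_k=\beta m_k\quad(k\ge3).
\end{equation}
On the other hand $s=\bar s\nu$, that is,
\begin{equation}\label{snu}
s_k=\sum_{j\ge0}\bar s_j\nu_{k+j}.
\end{equation}
Inserting (\ref{nu}) into (\ref{snu}) for $k\ge2$ and for $k=0$ yields
equations (\ref{Ek}) and (\ref{E0}) below.

Next multiply (\ref{force}) by $\bar z$ and integrate. We have
$\oint\bar z\,dn=-\oint n\,d\bar z=\I L$ and $\oint\bar z\,dz=2\I A$, while
$\oint zW'^2dz=-4\pi\I R^2(1+2s_2)$ by (\ref{Wprime}). Hence
\begin{equation*}
L=4\pi R^2(1+2\bar s_2)-2\gamma A ,
\end{equation*}
which shows in particular that $s_2$ is real. In view of (\ref{LA}) we have
proved the following.

\begin{proposition}\label{pr:nec}
For any bubble the coefficient $a=s_2$ is real, and
\begin{align}
s_k&=(Rw^2+\beta\,\bar s\,m)_k\qquad(k\ge2),\label{Ek}\\
1+\beta&=R(2+3a)+\beta\scal ms,\label{E0}\\
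\|s\|^2&=2R(1+2a)-\beta(1-D(s)).\label{virial}
\end{align}
\end{proposition}

So far we have ignored the Fourier coefficients of negative index in
(\ref{master}). For symmetric solutions a reflection argument recovers them.

\begin{proposition}\label{pr:suff}
Let $s\in\mathcal S$ be even, with real coefficients, and holomorphic without
zeros in a neighbourhood of $\overline\D$. If (\ref{Ek}) and (\ref{E0}) hold
with $a=s_2$ and real $R$, $\beta$, then (\ref{master}) holds.
\end{proposition}

\begin{proof}
Put $h=2R(1+a)-\beta+Rw^2+\beta m$. By (\ref{Ek}), (\ref{E0}) and parity, the
Fourier series of $s-\bar sh$ contains only negative powers of $w$. After
division by $\bar s$ the same is true of $\nu-h$. So (\ref{nu}) holds, and the
difference $E$ between the two sides of (\ref{master}) contains only negative
powers of $w$. Now
\begin{equation*}
\frac E\nu=-\frac{d}{d\theta}\arg\nu-1-R\,\frac{(w-\bar w)^2}{|s|^2}-\beta|s|^2
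\end{equation*}
is real. Therefore $E\bar s^2=|s|^2E/\nu$ is real and contains only negative
powers of $w$, hence it vanishes.
\end{proof}

\section{Uniqueness}\label{sec:uniq}

\subsection{A priori bounds}
The hypothesis $\gamma\le1$ enters through the next lemma.

\begin{lemma}\label{lem:apriori}
For any bubble with $0<\gamma\le1$,
\begin{equation*}
\|s\|^2\le\frac4\pi,\qquad 0\le a<\frac12,\qquad 0<\beta<0.26 .
\end{equation*}
\end{lemma}

\begin{proof}
We have $0<\beta\le R$, and $|a|<1/2$ by (\ref{areath}). The number
$\nu_0+\nu_2$ is the mean value of $\nu(1+\bar w^2)$ over the circle. Since
$|\nu|=1$, it does not exceed the mean value of $|1+w^2|$, which is $4/\pi$. By
(\ref{nu}),
\begin{equation*}
\nu_0+\nu_2=2R(1+2a)+(R-\beta)(1-2a).
\end{equation*}
Together with (\ref{virial}) and (\ref{areath}) this gives
\begin{equation}\label{chain}
\|s\|^2\le2R(1+2a)\le\frac4\pi .
\end{equation}

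Suppose that $a<0$. Then, by (\ref{nu}) and (\ref{chain}),
\begin{equation*}
\nu_2\ge R(1+2a)\ge\tfrac12\|s\|^2=\tfrac12(1+\|s-1\|^2)\ge\|s-1\| .
\end{equation*}
But (\ref{snu}) for $k=2$ and $\|\nu\|=1$ imply $a\ge\nu_2-\|s-1\|$, a
contradiction. So $a\ge0$, and (\ref{chain}) shows that $\beta\le R\le2/\pi$.

Finally, equation (\ref{Ek}) for $k=2$ says that
\begin{equation}\label{E2}
R=(1-2\beta)a-\beta\rho,\qquad\text{where}\quad
\rho=\sum_{j\ge2}\bar s_jm_{j+2}.
\end{equation}
From (\ref{areath}) and (\ref{chain}) we get
\begin{equation*}
|\rho|^2\le\|s-1\|^2\sum_{k\ge4}|m_k|^2
\le\Bigl(\frac4\pi-1\Bigr)\frac{1-4a^2}{3}\le\frac{1-4a^2}{10}.
\end{equation*}
Cauchy's inequality, applied with the unit vector $(2a,\sqrt{1-4a^2})$, now
gives
\begin{equation*}
\beta^2\le R^2\le\frac{(1-2\beta)^2}{4}+\frac{\beta^2}{10},
\end{equation*}
that is, $\beta-\beta^2/10\le1/4$. The left hand side increases on $[0,2/\pi]$
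and exceeds $1/4$ at $\beta=0.26$.
\end{proof}

\subsection{A convexity property}
For real $R$ and $\beta$, the equations (\ref{Ek}) are the Euler--Lagrange
equations in $\mathcal S$ of
\begin{equation*}
J_{R,\beta}(s)=\|s\|^2-2R\re s_2-\frac\beta2D(s).
\end{equation*}
To control the last term we use the following form of Carleman's inequality. If
$h$ and $\delta$ are power series and $\delta_0=\delta_1=0$, then
\begin{equation}\label{carleman}
\sum_{k\ge2}\frac{|(h\delta)_k|^2}{k-1}\le\|h\|^2\|\delta\|^2 .
\end{equation}
Indeed, $(h\delta)_k$ is a sum of $k-1$ products $h_{k-j}\delta_j$, and one
applies Cauchy's inequality to each such sum.

\begin{lemma}\label{lem:convex}
Let $s\in\mathcal S$ satisfy (\ref{Ek}) with real $R$, $\beta$, and let
$\tilde s\in\mathcal S$, $\tilde s\ne s$. Then
$J_{R,\beta}(\tilde s)>J_{R,\beta}(s)$ in each of the following cases:
\begin{itemize}
\item[(i)] $\beta\le0$, and $s$, $R$, $\beta$ come from a bubble;
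\item[(ii)] $0<\beta\le0.26$, both $\|s\|^2$ and $\|\tilde s\|^2$ are at most
$4/\pi$, and the function $m$ associated with $s$ satisfies
$\sum_{k\ge4}(k-1)|m_k|^2\le1$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta=\tilde s-s$, so that
$\tilde s^2-s^2=2s\delta+\delta^2=(s+\tilde s)\delta$. In
$J_{R,\beta}(s+\delta)$ the terms linear in $\delta$ add up to
$2\re\scal{\delta}{s-Rw^2-\beta\bar sm}$, which is zero by (\ref{Ek}). What
remains is
\begin{equation}\label{second}
J_{R,\beta}(\tilde s)-J_{R,\beta}(s)=\|\delta\|^2-\beta\re\scal{\delta^2}{m}
-\frac\beta2\sum_{k\ge2}\frac{|((s+\tilde s)\delta)_k|^2}{k-1}.
\end{equation}
Note that $\delta^2$ contains only powers $w^k$ with $k\ge4$.

In case (i) the claim is clear if $\beta=0$. If $\beta<0$ we use (\ref{nu}) to
write $\beta\scal{\delta^2}{m}=\scal{\delta^2}{\nu}$. This has modulus at most
$\|\delta\|^2$ because $|\nu|=1$, and the last term in (\ref{second}) is
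strictly positive.

In case (ii), inequality (\ref{carleman}) gives
$|\scal{\delta^2}{m}|\le\|\delta\|^2$ and bounds the last sum in (\ref{second})
by $\frac{16}{\pi}\|\delta\|^2$. Hence the right hand side of (\ref{second}) is
at least
\begin{equation*}
\Bigl(1-0.26\Bigl(1+\frac8\pi\Bigr)\Bigr)\|\delta\|^2>0 .\qedhere
\end{equation*}
\end{proof}

\subsection{Uniqueness and symmetry}
Two bubbles with the same $\gamma$ may a priori have different values of $R$,
and so minimize different functionals. To compare them we pass to a quotient
which does not involve $R$. Let
\begin{equation*}
Q_\gamma(s)=2(1+2\re s_2)-\gamma(1-D(s)).
\end{equation*}
For a bubble, $J_{R,\beta}$ differs from $\|\cdot\|^2-\frac R2Q_\gamma$ by a
constant, and (\ref{virial}) says that $RQ_\gamma(s)=\|s\|^2$. So whenever
Lemma~\ref{lem:convex} applies we have
\begin{equation*}
RQ_\gamma(\tilde s)<2\|\tilde s\|^2-\|s\|^2\le\frac{\|\tilde s\|^4}{\|s\|^2},
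\end{equation*}
and consequently
\begin{equation}\label{quotient}
\frac{Q_\gamma(\tilde s)}{\|\tilde s\|^4}<\frac{Q_\gamma(s)}{\|s\|^4}.
\end{equation}

\begin{theorem}\label{th:uniq}
For each $\gamma\le1$ there is, up to translation, at most one bubble. It is
symmetric with respect to a horizontal and a vertical line; equivalently, $s$ is
even and has real coefficients.
\end{theorem}

\begin{proof}
Let $s\ne\tilde s$ come from two bubbles with the same $\gamma$. If
$\gamma\le0$, case (i) of Lemma~\ref{lem:convex} applies to each of them. If
$0<\gamma\le1$, case (ii) does, by Lemma~\ref{lem:apriori} and (\ref{areath}).
So (\ref{quotient}) holds together with the opposite inequality, which is
absurd. Thus $\gamma$ determines $s$, and then also $R=\|s\|^2/Q_\gamma(s)$.

The mirror images of a bubble in the two coordinate axes are bubbles with the
same $\gamma$, with stream functions $-\psi(\bar z)$ and $\psi(-\bar z)$. Their
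coefficients are $\bar s_k$ and $(-1)^k\bar s_k$, and both must equal $s_k$.
\end{proof}

\section{The family of bubbles}\label{sec:fam}

\subsection{A fixed point problem}
We now solve (\ref{Ek}) and (\ref{E0}) by a contraction in a sequence space.
Such arguments have been used for local results in related problems, see
\cite{KTC}. Here a single contraction covers the whole family, because we take
$a=s_2$ rather than $\gamma$ as the parameter.

For even power series with real coefficients we use the submultiplicative norm
$\|h\|_*=\sum2^{k/2}|h_k|$. Given $a\in[0,\frac12]$, we look for
\begin{equation*}
s=1+aw^2+\tau,\qquad
\tau\in K_a=\{\tau_4w^4+\tau_6w^6+\dots:\ \|\tau\|_*\le\tfrac25a\}.
\end{equation*}
Then $m=2aw^2+\mu$, where
\begin{equation}\label{p}
\mu_k=\frac{p_k}{k-1},\qquad p=a^2w^4+2\tau+2aw^2\tau+\tau^2 .
\end{equation}
Let $N=N(a,\tau)$ be the sum of the terms of degree $k\ge4$ in the Fourier series
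of $\bar s\mu$. The equations (\ref{Ek}) with $k\ge3$ amount to
\begin{equation}\label{tail}
\tau=\beta N(a,\tau).
\end{equation}
The equation with $k=2$ is (\ref{E2}), where now
$\rho=a\mu_4+\sum_{j\ge4}\tau_j\mu_{j+2}$. If we use it to eliminate $R$,
equation (\ref{E0}) becomes
\begin{equation}\label{scalar}
\beta\,\Delta=(3a-1)(a+1),
\end{equation}
where
\begin{equation*}
\Delta=(1+2a)^2+r,\qquad r=(2+3a)\rho-\scal\mu\tau .
\end{equation*}
All of $\mu$, $N$, $\rho$, $r$ are polynomial maps of $(a,\tau)$. Derivatives in
$\tau$ are measured below in the operator norm induced by $\|\cdot\|_*$.

\begin{lemma}\label{lem:est}
For $0\le a\le\frac12$ and $\tau\in K_a$ we have $|\rho|\le0.15a$ and
\begin{gather*}
\|\mu\|_*\le\tfrac25a(\tfrac23+4.2a)\le1.11a,\quad
\|\partial_\tau\mu\|\le\tfrac23+0.92a\le1.13,\quad
\|\partial_a\mu\|_*\le1.5,\\
\|N\|_*\le(1+0.525a)\|\mu\|_*\le0.71,\quad
\|\partial_\tau N\|\le\tfrac23+1.6a,\quad
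\|\partial_aN\|_*\le2.2,\\
|r|\le1.05a^2,\quad \|\partial_\tau r\|\le1.3a,\quad |\partial_ar|\le1.5 .
\end{gather*}
\end{lemma}

\begin{proof}
Write $t=\|\tau\|_*$. The four terms of $p$ begin in degrees $4$, $4$, $6$, $8$.
Hence
\begin{equation*}
\|\mu\|_*\le\frac{4a^2+2t}{3}+\frac{4at}{5}+\frac{t^2}{7},\quad
\|\partial_\tau\mu\|\le\frac23+\frac{4a}5+\frac{2t}7,\quad
\|\partial_a\mu\|_*\le\frac{8a}3+\frac{4t}5 ,
\end{equation*}
and the first line follows from $t\le\frac25a$.

Multiplication by $\bar w^j$ followed by truncation has norm at most
$2^{-j/2}$, and $\sum2^{-j/2}|s_j|\le1+a/2+t/16\le1+0.525a$. This gives the bound
for $N$, as well as
\begin{align*}
\|\partial_\tau N\|&\le(1+0.525a)\|\partial_\tau\mu\|+\tfrac1{16}\|\mu\|_*,\\
\|\partial_aN\|_*&\le(1+0.525a)\|\partial_a\mu\|_*+\tfrac12\|\mu\|_* ,
\end{align*}
whence the second line.

Finally $|\rho|\le(a/4+t/32)\|\mu\|_*$ and $|\scal\mu\tau|\le t\|\mu\|_*/16$. So
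$r$, viewed as a linear functional of $\mu$, has norm at most $0.944a$, and
\begin{align*}
\|\partial_\tau r\|&\le0.944a\,\|\partial_\tau\mu\|
+(\tfrac{3.5}{32}+\tfrac1{16})\|\mu\|_*,\\
|\partial_ar|&\le0.944a\,\|\partial_a\mu\|_*+\tfrac{3.5}4\|\mu\|_*+3|\rho| .
\end{align*}
Inserting the first line we obtain the remaining bounds.
\end{proof}

Let $b(a)=\max(1-3a,\,0.26)$. Since $(1-3a)(\frac23+4.2a)\le0.77$ for all $a$,
and $1+0.525a\le1.175$ for $a\le\frac13$, we have
\begin{equation*}
b(a)(1+0.525a)(\tfrac23+4.2a)\le0.91,\qquad b(a)(\tfrac23+1.6a)\le\tfrac23
\end{equation*}
on $[0,\frac12]$. (Where $b(a)=0.26$ it suffices to check $a=\frac12$.)
Therefore
\begin{equation}\label{contr}
\|\beta N\|_*\le0.91\cdot\tfrac25a,\qquad
\|\beta\,\partial_\tau N\|\le\tfrac23\qquad\text{whenever }|\beta|\le b(a).
\end{equation}

\begin{proposition}\label{pr:fix}
For each $a\in(0,\frac12]$ the system (\ref{tail}), (\ref{scalar}) has exactly
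one solution $(\tau,\beta)$ with $\tau\in K_a$, and it depends
real-analytically on $a$. The sign of $\beta$ is that of $3a-1$, and the number
$R$ defined by (\ref{E2}) satisfies $R>\max(0,\beta)$. Moreover, $f(1)$ is a
strictly decreasing function of $a$ on $[\frac13,\frac12]$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:est}, $\Delta\ge(1+a)(1+2.5a)$. Thus (\ref{scalar}) defines
$\beta=B(a,\tau)$, with the stated sign and with
\begin{equation}\label{Bbound}
|B|\le\frac{|3a-1|}{1+2.5a}\le b(a).
\end{equation}
By (\ref{contr}), the map $T=BN$ sends $K_a$ into its interior, and
\begin{equation*}
\|\partial_\tau T\|\le|B|\,\|\partial_\tau N\|
+\frac{\|T\|_*\|\partial_\tau r\|}{\Delta}
\le|B|\,\|\partial_\tau N\|+0.04<1 .
\end{equation*}
So $T$ has a unique fixed point, which is analytic in $a$ by the implicit
function theorem.

If $a\le\frac13$, then $\beta\le0$ and $R=a+|\beta|(2a+\rho)\ge a$. If
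$a>\frac13$, then (\ref{Bbound}) gives
\begin{equation*}
R-\beta\ge a-\beta(1+2.15a)>a-(3a-1)\ge0 .
\end{equation*}

Now let $\frac13\le a\le\frac12$. Then $0\le B\le\frac29$, so
$\|\partial_\tau T\|\le0.4$. Also $0\le\partial_a\Delta\le9.5$, so that
$\partial_aB=(6a+2-B\,\partial_a\Delta)/\Delta$ lies between $0$ and $2$. Hence
$\|\partial_aT\|_*\le\frac29\cdot2.2+2\cdot0.71<2$. Along the curve of fixed
points we obtain
\begin{equation*}
\Bigl\|\frac{d\tau}{da}\Bigr\|_*\le\frac{2}{1-0.4}<3.4,\qquad
\Bigl\|\frac{d\mu}{da}\Bigr\|_*\le1.5+1.13\cdot3.4<6 .
\end{equation*}
Since $\mu$ begins in degree $4$, it follows that $|d\mu(1)/da|<\frac64$. Thus
$f(1)=1-2a-\mu(1)$ is strictly decreasing.
\end{proof}

\subsection{Univalence}
Denote by $f_a$ the function $f$ obtained from Proposition~\ref{pr:fix}, and put
$\gamma(a)=\beta/R$. Thus $\gamma(a)<1$. The function $s$ is holomorphic for
$|w|<\sqrt2$, and $|s-1|\le0.55$ in $\overline\D$. Hence
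\begin{equation*}
z=Rf_a(e^{-\I\theta})
\end{equation*}
is an immersed analytic closed curve with rotation index one. By
Proposition~\ref{pr:suff} its curvature is $|W'|^2-\gamma(a)$. If the curve is
simple, then $Rf_a$ maps $\D$ conformally onto its exterior by the argument
principle, and the curve bounds a bubble with parameter $\gamma(a)$. For
$a=\frac13$ we have $\beta=0$, $\tau=0$, $R=\frac13$, which is (\ref{mcleod}).

\begin{proposition}\label{pr:univ}
There is a number $a_*\in(\frac13,\frac12]$ such that the curve is simple for
$0<a<a_*$, and convex for $a\le\frac13$, while $f_a$ is not injective on
$\overline\D$ for $a_*\le a\le\frac12$. For $a=a_*$ the only multiple point of
the curve is a tangential contact at $f_a(1)=f_a(-1)=0$.
\end{proposition}

\begin{proof}
For $a\le\frac13$ the curvature is nonnegative and the rotation index is one, so
the curve is simple and convex.

Let $a\ge\frac13$ and write $f_a(e^{-\I\theta})=X+\I Y$, where
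\begin{equation*}
X=\cos\theta-\sum m_k\cos(k-1)\theta,\qquad
Y=\sin\theta+\sum m_k\sin(k-1)\theta ,
\end{equation*}
and $k\ge2$ is even. The curve consists of the arc $|\theta|\le\pi/2$, whose ends
lie on the imaginary axis, and of the mirror image of this arc in that axis.
Assume $|\theta|<\pi/2$. Then $|\cos(k-1)\theta|\le(k-1)\cos\theta$. Also
$k-1\le\frac34\,2^{k/2}$ for even $k\ge4$, and $\|p\|_*\le1.84$ by (\ref{p}).
Therefore
\begin{equation}\label{Y}
Y'(\theta)\ge(1+2a-\tfrac34\|p\|_*)\cos\theta>0 .
\end{equation}
Next,
\begin{equation*}
X(\theta)-f_a(1)\cos\theta
=\sum_{k\ge4}\frac{2p_k}{k-1}\,\sin\frac{k\theta}2\,\sin\frac{(k-2)\theta}2 .
\end{equation*}
The term with $k=4$ equals $\frac43p_4\sin^2\theta\cos\theta$. For the others we
use that one of the integers $k/2$, $k/2-1$ is even, together with
$|\sin j\theta|\le j|\sin\theta|$ and
$|\sin2j\theta|\le2j|\sin\theta|\cos\theta$. This bounds the term of index
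$k\ge6$ by
\begin{equation*}
\frac{k(k-2)}{2(k-1)}\,|p_k|\sin^2\theta\cos\theta
\le\frac3{10}\,2^{k/2}|p_k|\sin^2\theta\cos\theta .
\end{equation*}
With $t=\|\tau\|_*\le\frac25a$ we conclude from (\ref{p}) that
\begin{equation}\label{X}
X(\theta)\ge(f_a(1)+c\sin^2\theta)\cos\theta,
\end{equation}
where
\begin{equation*}
c=\frac43a^2-\frac23t-\frac3{10}(4at+t^2)\ge\frac{a(302a-100)}{375}>0 .
\end{equation*}
If $f_a(1)>0$, then (\ref{Y}) and (\ref{X}) show that the open arc is a graph
over an interval of the imaginary axis and lies in the open right half-plane. So
the curve is simple.

For $a=\frac13$ we have $f_a(1)=\frac8{27}$. For $a=\frac12$ the curve is not
simple, by (\ref{areath}), hence $f_a(1)\le0$. By Proposition~\ref{pr:fix},
$f_a(1)$ vanishes at exactly one point $a_*\in(\frac13,\frac12]$, and is positive
before it and negative after it. The statement for $a=a_*$ follows from
(\ref{Y}) and (\ref{X}), both tangents at the origin being vertical. If
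$a\ge a_*$, then $f_a$, which is real on $(0,1]$ and tends to $+\infty$ at $0$,
has a zero $w_0\in(0,1]$. Being odd, it also vanishes at $-w_0$.
\end{proof}

\subsection{The classification}
It remains to see that the construction misses no bubble.

\begin{theorem}\label{th:main}
Let $\gamma_*=\gamma(a_*)$. Then $0<\gamma_*<1$, and a bubble with parameter
$\gamma\le1$ exists if and only if $\gamma<\gamma_*$. This bubble
$\Omega_\gamma$ is unique up to translation. It has an analytic boundary and a
horizontal and a vertical axis of symmetry, and it is convex if and only if
$\gamma\le0$.

When centred at the origin, $\Omega_\gamma$ depends continuously on $\gamma$. As
$\gamma\to-\infty$, the rescaled bubble $|\gamma|\,\Omega_\gamma$ tends to the
unit disk. As $\gamma\to\gamma_*$, the boundary tends to an immersed analytic
curve whose only multiple point is a tangential contact of the two stagnation
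points.
\end{theorem}

\begin{proof}
By Proposition~\ref{pr:univ}, each $a\in(0,a_*)$ gives a bubble with parameter
$\gamma(a)<1$. The function $\gamma(a)$ is continuous on $(0,a_*]$, and
injective on $(0,a_*)$ by Theorem~\ref{th:uniq}. As $a\to0$ we have $s\to1$,
$\beta\to-1$ and $R\to0$, so $\gamma(a)\to-\infty$ and $|\gamma|R\to1$. Hence
$\gamma(a)$ is an increasing homeomorphism of $(0,a_*)$ onto
$(-\infty,\gamma_*)$, and $0=\gamma(\frac13)<\gamma_*<1$. A bubble with
$\gamma>0$ is not convex, because $\kappa=-\gamma$ at its stagnation points. In
view of Theorem~\ref{th:uniq} and Proposition~\ref{pr:univ}, only the
nonexistence for $\gamma_*\le\gamma\le1$ is left to prove.

Consider an arbitrary bubble with $0<\gamma\le1$ and its data $s$, $R$, $\beta$,
$a$. By Theorem~\ref{th:uniq} and Lemma~\ref{lem:apriori}, $s$ is even and real,
$0\le a<\frac12$ and $0<\beta\le b(a)$. Keep $a$ and $\beta$ fixed. By
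(\ref{contr}), equation (\ref{tail}) has a solution $\tilde\tau\in K_a$. The
function $\tilde s=1+aw^2+\tilde\tau$ then satisfies (\ref{Ek}) with the same
$\beta$ and with some real $\tilde R$, given by (\ref{E2}). Moreover
\begin{equation*}
\|\tilde s\|^2\le1+\frac14+\frac1{400}<\frac4\pi,\qquad
\sum_{k\ge4}(k-1)|\tilde\mu_k|^2\le\|\tilde\mu\|_*^2<1 .
\end{equation*}
So if $\tilde s\ne s$, case (ii) of Lemma~\ref{lem:convex} applies in both
directions:
\begin{equation*}
J_{R,\beta}(\tilde s)-J_{R,\beta}(s)>0>
J_{\tilde R,\beta}(\tilde s)-J_{\tilde R,\beta}(s).
\end{equation*}
But the two differences are equal, since $\tilde s_2=s_2$. Therefore
$s=\tilde s$, that is, $s-1-aw^2\in K_a$. Here $a>0$, for otherwise $s=1$ and
$R=0$ by (\ref{E2}). As the bubble also satisfies (\ref{scalar}), it is the
solution in Proposition~\ref{pr:fix}. Its conformal map is injective on
$\overline\D$, so $a<a_*$ and $\gamma=\gamma(a)<\gamma_*$.
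\end{proof}

Since a convex bubble has $\gamma\le0$, no condition on the pressure is needed in
the following.

\begin{corollary}
Every convex bubble is a translate of $\Omega_\gamma$ for some $\gamma\le0$.
\end{corollary}

\begin{remark}
A few steps of the iteration, carried out without error control, give
$a_*\approx0.4598$, with $\tau_4\approx0.0115$, $\tau_6\approx0.0003$,
$\beta\approx0.1455$ and $R\approx0.3207$. Thus $\gamma_*\approx0.4537$, in
agreement with the pinch-off value computed in \cite{Shankar}, where the
parameter is $\Gamma=-\gamma$. These numbers are not used in the proofs.
\end{remark}

\section{Application to an isoperimetric inequality}\label{sec:iso}

For an arbitrary Jordan domain with $C^2$ boundary put
\begin{equation*}
P=2\pi R^2(1+2\re s_2).
\end{equation*}
By (\ref{Wprime}), $P$ is $2\pi$ times the real part of the dipole coefficient of
the complex potential. Classically, it is the sum of the area and the added mass
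in the direction of the stream. By (\ref{LA}),
\begin{equation*}
\frac{P-\gamma A}{L^2}=\frac{Q_\gamma(s)}{4\pi\|s\|^4}.
\end{equation*}
In case (i) of Lemma~\ref{lem:convex} the competitor $\tilde s$ is unrestricted.
Hence (\ref{quotient}) and Theorem~\ref{th:main} give the following.

\begin{corollary}
Let $\lambda\ge0$. Among all Jordan domains with $C^2$ boundary, the quotient
$(P+\lambda A)/L^2$ is maximal exactly for the translates and dilates of
$\Omega_{-\lambda}$. In particular,
\begin{equation*}
P\le\frac{27}{40\pi}\,L^2,
\end{equation*}
with equality only for McLeod's shape.
\end{corollary}

The variational point of view on convex equilibria goes back to Garabedian
\cite{Garabedian}, and we claim no priority for it, nor for existence in the
convex range.

\section{Pressures below the ambient one}\label{sec:low}

The restriction $\gamma\le1$ can be expressed in terms of the flow alone. For any
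bubble, (\ref{nu}) gives $\nu_0-\nu_2=(R-\beta)(1+2a)$. Since
$\nu=ne^{-\I\theta}$, this real number is the mean value of $2\sin\theta\,\im n$
over the circle. On $\partial\Omega$ we also have
$\psi_y\,|dz|=2R\sin\theta\,\im n\,d\theta$. Therefore
\begin{equation*}
(1-\gamma)P=\int_{\partial\Omega}\psi_y\,|dz| ,
\end{equation*}
where $P>0$ by (\ref{areath}). Now $\psi_y$ is the component of the velocity in
the direction of the stream. So Theorem~\ref{th:main} lists all bubbles for which
this component has a nonnegative mean over the boundary. We expect that there are
no others, but Lemma~\ref{lem:apriori} uses $\beta\le R$ in an essential way, and
we have no proof.

\end{document}
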